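\documentclass{amsart}
\usepackage{amssymb, amsthm, amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\theoremstyle{remark}
\newtheorem{disc}[thm]{Discussion}

\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\Car}{\mathcal C}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Disc}{Disc}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title[Dense F--pure type in dimension three]{Normal threefold singularities of
dense F--pure type are log canonical}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\section{Introduction}

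A normal domain $R$, finitely generated over a field, is {\it log canonical}\/
in the sense of de Fernex and Hacon \cite{dFH} if $X=\Spec R$ carries an
effective $\Q$--divisor $\Delta$ such that $K_X+\Delta$ is $\Q$--Cartier and
the pair $(X,\Delta)$ is log canonical. Hara and Watanabe proved that a normal
$\Q$--Gorenstein ring of characteristic zero is log canonical if a dense set of
its reductions modulo $p$ is F--pure, \cite{HW}. We remove the
$\Q$--Gorenstein hypothesis in dimension three.

\begin{thm}\label{main}
Let $R$ be a normal domain of dimension three, finitely generated over a field
of characteristic zero. If $R$ is of dense F--pure type, then $R$ is log
canonical.
\end{thm}

A Frobenius splitting of a reduction of $R$ gives a log canonical boundary on
that reduction. Its denominators grow with $p$, so it need not come from
characteristic zero, and indeed a ring can be log canonical modulo almost every
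prime without being log canonical, see Discussion \ref{cones}. The point is
therefore to bound the denominators. An {\it $n$--complement}\/ of a normal
variety $X$ at a point $x$ is an effective $\Q$--divisor $B$ such that, near
$x$, the pair $(X,B)$ is log canonical and $n(K_X+B)\sim0$. Theorem \ref{main}
follows from:

\begin{thm}\label{bounded}
There is a positive integer $N$ with the following property. Let $X$ be a
normal threefold over an algebraically closed field of characteristic $p>5$,
and let $x$ be a closed point at which $X$ is F--pure. Then $X$ has an
$N$--complement at $x$.
\end{thm}

Theorem \ref{main} answers, for threefold singularities, the local form of a
question of Schwede and Smith, who asked whether projective varieties of dense
globally F--split type are of Calabi--Yau type, \cite[Question 7.1]{SS}. Gongyo
and Takagi settled that question for surfaces, \cite{GT}, and their result can
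be recovered by applying Theorem \ref{bounded} to cones. Our starting point was
Singh's theorem that a $\Q$--Gorenstein ring of splinter type is log terminal,
\cite{Si}. Corollary \ref{splinter} shows that every three-dimensional ring of
splinter type is log canonical. We do not settle the companion question,
whether F--regular type implies log terminal without a $\Q$--Gorenstein
hypothesis, and our method is limited to dimension three.

Complements were introduced by Shokurov. In characteristic zero they are
bounded for varieties of Fano type, \cite{PS, Bi2}, and for log canonical
threefolds, \cite{FMX, CHX}, and we follow the strategy of these papers:
construct a complement on a surface and lift it. In positive characteristic,
Jiang has studied threefolds of Fano type, \cite{J1, J2}, and we use his bound
for surfaces. The main work here concerns singularities that admit no klt
boundary, for which boundedness is false without F--purity. The splitting
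supplies the vanishing theorems, and it controls the multiple fibers of genus
one fibrations. Lemma \ref{index} adapts an argument of Fujino, \cite{Fu}, and
the use of the Hasse invariant in adjunction goes back to Das and Schwede,
\cite{DS}.

\section{Preliminaries}

Until Definition \ref{type}, varieties are quasi-projective over an
algebraically closed field $k$ of characteristic $p>5$, boundaries are
rational, and $q=p^e$. Our terminology is that of \cite{Ko}. An {\it lc
place}\/ of a log canonical (lc) pair is a prime divisor over it of log
discrepancy zero, and its image is an {\it lc center}. If $T$ is a component of
a reduced divisor $S$ on $V$, we write $(K_V+S)|_T=K_T+\Diff_T$, always working
on the normalization of $T$. When $(V,S)$ is lc, so is $(T,\Diff_T)$, and the
coefficients of $\Diff_T$ are {\it standard}, i.e., equal to $1$ or to $1-1/d$
for a positive integer $d$.

We first collect the results that we quote.

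\begin{thm}\label{known}
\begin{enumerate}
\item[(a)] \cite{Bi1, Wa} An lc threefold pair has a $\Q$--factorial dlt
modification, which may be chosen to extract finitely many given lc places. A
dlt threefold pair which is projective and birational over a normal variety $Z$
has a log canonical model over $Z$.

\item[(b)] \cite[Corollary 1.5]{FW} An intersection of lc centers of an lc
threefold pair is a union of lc centers.

\item[(c)] \cite[Corollary 10.1]{BMP} A threefold pair is lc near a boundary
component $T$ of coefficient one if the pair induced on the normalization of
$T$ is lc.

\item[(d)] \cite[Theorem 1.2]{NT} Let $V\to X$ be a projective birational
morphism of normal threefolds, and let $\Delta\ge0$. If $-(K_V+\Delta)$ is nef
over $X$, the non-klt locus of $(V,\Delta)$ has connected fibers over $X$.

\item[(e)] \cite[Theorems 3 and 19]{BK} Let $(V,\Delta)$ be a dlt threefold
pair. Then $\OO_V(M)$ is Cohen--Macaulay for every $\Q$--Cartier Weil divisor
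$M$. If $h:U\to V$ is a log resolution and $M'$ is a divisor on $U$ with
$M'\sim_{\Q,V}K_U+\Delta'$, where $\lfloor\Delta'\rfloor=0$ and
$h_*\Delta'\le\Delta$, then $R^ih_*\OO_U(M')=0$ for $i>0$.

\item[(f)] \cite[Lemma 5 and Theorem 19]{BK} Let $(V,S)$ be a plt threefold
pair, and let $S$ and the Weil divisor $M$ be $\Q$--Cartier. Then $S$ is
normal, $\OO_V(M)/\OO_V(M-S)=\OO_S(\lfloor M|_S\rfloor)$, and the fractional
part of $M|_S$ is at most $\Diff_S$.

\item[(g)] Let $S$ be a projective surface of Fano type and $(S,\Delta)$ a klt
pair. If $M$ is a Weil divisor with $M-K_S-\Delta$ nef and big, then
$H^1(S,\OO_S(M))=0$, \cite[Theorem 1.1]{ABL}. There is an integer $n_1$,
independent of $p$, such that if $\Delta$ has standard coefficients and
$-(K_S+\Delta)$ is nef, then some $\Delta^+\ge\Delta$ has $(S,\Delta^+)$ lc and
$n_1(K_S+\Delta^+)\sim0$, \cite{J1}.

\item[(h)] \cite[Proposition 2.15]{GNT} Let $x$ be a closed point of a klt
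threefold pair on $X$. There are a projective birational morphism $V\to X$ and
a $\Q$--factorial plt pair $(V,S+\Delta)$ such that the prime divisor $S$ is
the reduced fiber over $x$, the divisor $-S$ is nef over $X$, and
$-(K_V+S+\Delta)$ is ample over $X$.
\end{enumerate}
\end{thm}

In (a), one reduces to projective varieties by compactifying a log resolution.
The last statement of (g) follows by adjunction from \cite[Theorem 1.3]{J1},
applied to $S\times\mathbb A^1\to\mathbb A^1$ with boundary
$\Delta\times\mathbb A^1+S\times\{0\}$.

\begin{disc}\label{splitting}
Let $X$ be a normal variety. Maps $F_*\OO_X\to\OO_X$ correspond to sections of
$\OO_X((1-p)K_X)$. If $\Omega$ is a nonzero rational form of top degree, the
section $u\Omega^{1-p}$ corresponds to $f\mapsto\Car(uf\Omega)/\Omega$, where
$\Car$ is the Cartier operator.

Let $\phi$ be such a map with $\phi(1)=1$, extended to the function field. On a
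normal variety $Y$ which is projective and birational over $X$, write
$(p-1)\Delta_Y$ for the divisor of the corresponding rational section. Then
$(p-1)(K_Y+\Delta_Y)\sim0$, the pairs $(Y,\Delta_Y)$ are crepant to one
another, and $\phi^e$ has divisor $(q-1)\Delta_Y$. Let $\delta$ be the
coefficient of a prime divisor in $\Delta_Y$. A local computation shows that
$\phi$ preserves its valuation ring if $\delta\ge0$, and also the maximal ideal
if $\delta=1$. If $\delta>1$, the ring would be sent into the maximal ideal,
contrary to $\phi(1)=1$. Hence $(X,\Delta_X)$ is lc, see \cite{HW, SS}, and
$\phi$ preserves the ideal of every lc center on $Y$ whenever $\Delta_Y\ge0$.
\end{disc}

The next lemma is a form of the vanishing theorem of Mehta and Ramanathan,
\cite{MR}.

\begin{lem}\label{vanishing}
In Discussion \ref{splitting}, let $X$ be affine, let $\Delta_Y\ge0$, and let
$M$ be a $\Q$--Cartier Weil divisor on $Y$.
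\begin{enumerate}
\item[(a)] Let $S\le\Delta_Y$ be a reduced $\Q$--Cartier divisor such that
$M-\epsilon S$ is ample for some rational $0<\epsilon<1$. Then
$H^1(Y,\OO_Y(M-S))=0$.

\item[(b)] Let $Z$ be a union of lc centers of $(Y,\Delta_Y)$, with $M$ Cartier
at its generic points, and let $I_Z(M)\subseteq\OO_Y(M)$ consist of the
sections vanishing at these points. Suppose that $M+\Gamma$ is ample, where
$0\le\Gamma\le\Delta_Y$, the divisor $(p-1)\Gamma$ is integral, and $\Gamma$
contains no component of $Z$. Then $H^1(Y,I_Z(M))=0$.
\end{enumerate}
\end{lem}

\begin{proof}
The $q$th power maps
$$
\OO_Y(M-S)\to\OO_Y(qM-\lceil\epsilon q\rceil S),\qquad
I_Z(M)\to I_Z(qM+(q-1)\Gamma)
$$
are split by $\phi^e$, so they are injective on $H^1$. As $q$ grows, the
targets are twists of finitely many fixed coherent sheaves by increasing powers
of an ample line bundle. Now apply Serre vanishing.
\end{proof}

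\begin{lem}\label{extract}
Let $(Y,D)$ be an lc threefold pair with $D$ reduced, and let $W$ be an lc
center of dimension at most one. There are a projective birational morphism
$g:V\to Y$ with $V$ normal, and a reduced $\Q$--Cartier divisor $S$ on $V$
whose components are lc places, such that $-S$ is $g$--ample,
$g^{-1}(W)=\Supp S$, and $g$ is an isomorphism away from $S$.
\end{lem}

\begin{proof}
Take a $\Q$--factorial dlt modification $(Y_1,D_1)$ on which some divisor has
image $W$, and let $S_1$ be the sum of the components of $D_1$ mapping into
$W$. Let $V$ be the log canonical model of $(Y_1,D_1-\frac12S_1)$ over $Y$, and
let $S$ be the image of $S_1$. Then $-S$ is $g$--ample, so every contracted
curve lies in $S$. By the negativity lemma, the pullback of $S$ to a common
resolution is at least that of $S_1$. Hence $g(S)=W$, and the rest follows
because the fibers of $g$ are connected.
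\end{proof}

\begin{lem}\label{lift}
Let $V\to X$ be a projective birational morphism of normal threefolds, and $S$
a reduced divisor meeting the fiber over $x$. Assume that $(V,S)$ is lc, that
$V\setminus S$ is klt, and that $L=-(K_V+S)$ is nef over $X$. Let $nG\in|nL|$
contain no component of $S$. If $(T,\Diff_T+G|_T)$ is lc for every component
$T$ of $S$, then $X$ has an $n$--complement at $x$.
\end{lem}

\begin{proof}
By Theorem \ref{known}(c), the pair $(V,S+G)$ is lc near $S$. For
$0<\epsilon<1$ the non-klt locus of $(V,S+(1-\epsilon)G)$ therefore equals $S$
near $S$, and by Theorem \ref{known}(d) it has no other points over $x$.
Letting $\epsilon$ tend to zero, we see that $(V,S+G)$ is lc near the fiber.
Since $n(K_V+S+G)\sim0$, the image of $S+G$ is an $n$--complement.
\end{proof}

\begin{lem}\label{rounding}
Let $I\subset[0,1]\cap\Q$ be a finite set containing $0$ and $1$, and put
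$\Phi=\{1-c/m: c\in I,\ m\in\Z_{>0}\}$. There is a multiple $n$ of $12$ with
the following property. If $B$ is a divisor on $\PP^1$ with coefficients in
$\Phi$, and $\deg B\le a\le2$ with $12a\in\Z$, then there is $B^+\ge B$ of
degree $a$, with coefficients at most one, such that $nB^+$ is integral.
\end{lem}

\begin{proof}
This is a standard compactness argument, compare \cite[\S3]{J1}. The set $\Phi$
is compact, and its only accumulation point is $1$. So $B$ has at most $\ell$
components, with $\ell$ depending only on $I$. For each of the finitely many
values of $a$, the vectors in $\Phi^\ell$ with sum at most $a$ form a compact
set, and each of them dominates, coordinatewise, all the vectors near it. Hence
finitely many of them dominate all the others. Let $n$ clear their
denominators. Raise $B$ to one of these vectors, and add new points with
coefficient $1/n$ until the degree is $a$.
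\end{proof}

\begin{disc}\label{cover}
Let $(Y,D)$ be lc with $D$ reduced, and suppose that the Cartier index $r$ of
$K_Y+D$ at a point $y$, not necessarily closed, is prime to $p$. Taking an
$r$th root of a local generator of $\OO_Y(r(K_Y+D))$ gives the {\it index one
cover}\/ $(\tilde Y,\tilde D)$ of a neighborhood of $y$. It has a single point
$\tilde y$ over $y$, with the same residue field, by the argument of \cite[Lemma
2.3 and Discussion 2.4]{Si}. The root is a generator $\Omega$ of
$\OO(K_{\tilde Y}+\tilde D)$, and a generator $\gamma$ of the Galois group
satisfies $\gamma^*\Omega=\zeta\Omega$, with $\zeta$ a primitive $r$th root of
unity. The cover is Galois of degree prime to $p$, so it multiplies log
discrepancies by ramification indices. Thus $(\tilde Y,\tilde D)$ is lc, and
its lc places are the divisors lying over those of $(Y,D)$.
\end{disc}

\begin{lem}\label{index}
In Discussion \ref{cover}, suppose that $\dim Y=3$ and that $y$ is a closed
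point which is an lc center. Then $r\le66$.
\end{lem}

\begin{proof}
Fix an lc place $T_0$ centered at $\tilde y$. Apply Lemma \ref{extract} to
$\tilde y$, and then take a $\Q$--factorial dlt modification $U$ on which $T_0$
and $\gamma T_0$ are divisors. The fiber of $U$ over $\tilde y$ is a connected
union of lc places. For a component $T$ of this fiber, let $\omega_T$ be the
residue of $\Omega$. On the minimal resolution $T'$ of $T$ we have
$\dv\omega_T=-C$, where $C$ is effective and integral and $(T',C)$ is lc. So
$C$ is a nodal curve with trivial dualizing sheaf, and each connected component
of $C$ is an elliptic curve or a cycle of rational curves.

Let $\mathcal R(T)$ be the set of pairs $(E,\pm\alpha)$, up to birational
isomorphism, where $E$ is a prime divisor over $T$ along which $\omega_T$ has a
pole, and $\alpha$ is the residue. Such an $E$ is a component of $C$ or arises
by repeatedly blowing up nodes. We claim that $\mathcal R(T)$ has at most one
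element. This is clear if $C$ is empty or an elliptic curve. If $C$ is a cycle,
the residue theorem shows that all the pairs are $(\PP^1,\pm c\,dz/z)$ for a
single $c\in k^*$. If $C$ is disconnected, then $H^1(T',\OO(K_{T'}))\ne0$, so
$T'$ is birationally ruled over a curve of positive genus. No connected
component of $C$ lies in a fiber, and $C$ has degree two on the fibers. Hence
$C$ consists of two disjoint sections, and their residues are opposite. This
proves the claim.

If two components of the fiber meet, they meet along a curve, at whose generic
point the boundary has simple normal crossings, and the two iterated residues
on that curve agree up to sign. By connectedness,
$\mathcal R(T_0)=\mathcal R(\gamma T_0)$. So $\mathcal R(T_0)$ is unchanged
when the forms are multiplied by $\zeta$. For a rational curve this gives
$\zeta=\pm1$, and for an elliptic curve it gives $\zeta^{12}=1$.

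If $\mathcal R(T_0)$ is empty, the fiber is $T_0$ alone, and $T_0'$ is a K3 or
an abelian surface. It has an automorphism of finite order which multiplies the
$2$--form by $\zeta$. On a K3 surface the order is at most $66$, \cite{Ke}. On
an abelian surface the linear part acts faithfully on a Tate module of rank
four, with rational characteristic polynomial, so its order is at most $12$.
\end{proof}

We also need the klt case. The filtration by multiples of $S$ in its proof is
taken from \cite{HWi, BK}.

\begin{lem}\label{klt}
If a normal threefold $X$ admits a klt boundary, it has an $n_1$--complement at
every closed point $x$.
\end{lem}

\begin{proof}
We may assume that $X$ is affine, and we localize cohomology groups at $x$.
Take $(V,S+\Delta)$ as in Theorem \ref{known}(h). After adding an ample
$\Q$--divisor to $\Delta$, \cite[Lemma 9.2]{Bi1}, the pair is still plt and
$L:=-(K_V+S)\sim_\Q\Delta$. Since $V$ is of Fano type over $X$, nef divisors
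are semiample and we may run a minimal model program for any divisor,
\cite{BW}. Run one for $L$ over the ample model of $-S$, and call the result
$V_0$. Here $-S$ is still nef, so $S$ is still the fiber over $x$. Now run the
program for $L$ over $X$, with scaling of $-S$. Writing $M_t=(n_1+1)L-tS$, we
obtain
$$
V_0\dashrightarrow V_1\dashrightarrow\dots\dashrightarrow V_\ell,\qquad
\infty=t_{-1}>t_0\ge\dots\ge t_\ell=0,
$$
where $M_t$ is nef on $V_i$ for $t_i\le t\le t_{i-1}$, and $M_{t_i}$ has the
same pullback from $V_i$ and from $V_{i+1}$.

All contracted curves lie in $\Supp\Delta$, so $S$ is not contracted, and each
$(V_i,S+\Delta)$ is plt with $K_{V_i}+S+\Delta\sim_\Q0$. The restriction
$\Delta|_S$ is big on each model, because $\Delta$ contains the transform of an
ample divisor. Hence $S$ is of Fano type on each model. Moreover $M_t|_S$ is
big for $t\ge0$, since $-S$ is $\Q$--linearly equivalent to an effective
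divisor not containing $S$.

Put $P_t=K+\lceil M_t\rceil=K+(n_1+1)L-\lfloor t\rfloor S$. We claim that
\begin{equation}\label{wall}
H^1(V_i,\OO(P_t))=0\quad\text{for } t_i\le t\le t_{i-1}.
\end{equation}
If $j$ is an integer in this interval, then $P_{j-1}=K+S+M_j$, and Theorem
\ref{known}(f),(g) give $H^1(\OO(P_{j-1})/\OO(P_j))=0$. On $V_0$ this holds for
all $j\ge t_0$, so \eqref{wall} for $i=0$ follows from the theorem on formal
functions. On any $V_i$ it shows that the vanishing persists as $t$ decreases.
To pass from $V_i$ to $V_{i+1}$ at $t=t_i$, let $M$ be the pullback of $M_t$ to
a common log resolution $U$. By Theorem \ref{known}(e), the sheaf
$\OO_U(K_U+\lceil M\rceil)$ has no higher direct images on either model. Its
direct image on either is $\OO(P_t)$, because the boundary
$(t-\lfloor t\rfloor)S$ is klt. So the two groups $H^1$ agree, which proves
\eqref{wall}.

On $V_\ell$ the divisor $L$ is nef, and $P_0=n_1L-S$. By Theorem
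\ref{known}(g), the pair $(S,\Diff_S)$ has a complement $\Delta^+$ of index
$n_1$. It defines a section of $\OO_S(\lfloor n_1L|_S\rfloor)$, which lifts to
a section of $\OO(n_1L)$ by \eqref{wall}. Now apply Lemma \ref{lift}.
\end{proof}

\section{The main result}

\begin{proof}[Proof of Theorem \ref{bounded}]
We freely replace $X$ by an affine neighborhood of $x$. Choose a Frobenius
splitting $\phi$ of $X$, and use the notation of Discussion \ref{splitting}.

\smallskip
{\it Step 1. A model with a smallest lc center.}
Let $(Y_0,D_0+\Gamma_0)$ be a $\Q$--factorial dlt modification of
$(X,\Delta_X)$, where $D_0$ is the integral part of the boundary. For small
rational $\epsilon>0$ the pair $(Y_0,D_0+(1+\epsilon)\Gamma_0)$ is dlt. Let
$(Y,D+(1+\epsilon)\Gamma)$ be its log canonical model over $X$. Then
$\Delta_Y=D+\Gamma$, and
$$
A:=-(K_Y+D)\sim_\Q\Gamma
$$
is ample. Since $(Y,\Delta_Y+\epsilon\Gamma)$ is lc, the divisor $\Gamma$
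contains no lc center of $(Y,\Delta_Y)$. Hence $(Y,D)$ and $(Y,\Delta_Y)$ have
the same lc places, and $(p-1)A$ is Cartier at the generic point of every lc
center.

Shrink $X$ so that every lc center meets the fiber over $x$. If $Z$ is the
union of two of them, Lemma \ref{vanishing}(b) with $M=0$ shows that
$H^0(X,\OO_X)\to H^0(Z,\OO_Z)$ is surjective. So the fiber of $Z$ over $x$ is
connected, and the two centers meet. By Theorem \ref{known}(b), either there is
no lc center, or there is an lc center $W$ contained in all the others.

\smallskip
{\it Step 2. The case where there is no lc center, or $\dim W\ge1$ and
$W\subseteq D$.}
In this case all lc centers lie in $D$ and have codimension at most two. An lc
surface singularity with nonzero boundary is rational, and hence
$\Q$--factorial. So some multiple $mD$ is Cartier at the generic points of all
the centers. For sufficiently large and divisible $\ell$, a general
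$D'\in|mD+\ell A|$ contains none of them. The divisor $D'/m-D$ is
$\Q$--Cartier, and has negative order along every lc place. Hence, for small
$\delta>0$, the boundary $D+\delta(D'/m-D)$ is klt, and its log canonical
divisor is anti-ample. Adding a suitable ample $\Q$--divisor and pushing
forward, we obtain a klt boundary on $X$. By Lemma \ref{klt}, there is an
$n_1$--complement at $x$.

\smallskip
{\it Step 3. The case where $W$ is a point $w$.}
The index $r$ of $A$ at $w$ divides $p-1$, so $r\le66$ by Lemma \ref{index}. By
Lemma \ref{vanishing}(b), some $s\in H^0(Y,\OO_Y(rA))$ does not vanish at $w$.
The section $s^{(p-1)/r}$ defines a map $\psi:F_*\OO_Y\to\OO_Y$, and near $w$
we have $\psi(f)=\phi(uf)$ for a unit $u$. Since $\phi$ is a splitting which
preserves the ideal of $w$, the function $\psi(1)\in H^0(X,\OO_X)$ does not
vanish at $w$, and so is a unit at $x$. Thus $\psi(1)^{-1}\psi$ is a splitting
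near $x$, with boundary $D+\frac1r\dv s$ on $Y$. By Discussion \ref{splitting},
the image of this boundary is an $r$--complement at $x$.

\smallskip
In the remaining case, $W$ is a curve not contained in $D$. Every component of
$D$ would contain $W$, so $D=0$ and $W$ is the only lc center. Let $\eta$ be
its generic point, $K$ its function field, and $C$ its normalization. Fix a
nonzero rational $1$--form $\vartheta$ on $C$, and put $K_C=\dv\vartheta$.

\smallskip
{\it Step 4. The singularity at $\eta$.}
Form the index one cover $\tilde Y$ at $\eta$, with $\tilde\eta$, $r$, $\Omega$
and $\zeta$ as in Discussion \ref{cover}. Since $\eta\notin\Gamma$, we have
\begin{equation}\label{phi}
\phi(f)=\Car(uf\Omega)/\Omega
\end{equation}
for a unit $u\in\OO_{Y,\eta}$, and this formula extends $\phi$ to
$k(\tilde Y)$. It induces a splitting $\phi_K$ of $K$ and, for each lc place
$\tilde T$ over $\tilde\eta$, a splitting of $k(\tilde T)$ extending $\phi_K$.
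If $f\in k(\tilde T)$ and $f^p\in K$, then $f=\phi_K(f^p)\in K$. As
$[K:K^p]=p$, it follows that $k(\tilde T)$ is separable over $K$.

Let $E$ be the reduced exceptional curve of a dlt modification of the surface
singularity $\Spec\OO_{\tilde Y,\tilde\eta}$. It is geometrically connected
over $K$, and its dualizing sheaf is trivial. Its components are regular and
geometrically reduced, of genus at most one, so they are smooth because $p>3$,
\cite{Tate}. Their intersection points have degree at most two over the fields
of constants, and so are separable over $K$. Hence, over a separable closure of
$K$, the curve $E$ is an elliptic curve or a cycle of rational curves. Write
the residue of $\Omega$ along $E$ as $\alpha\wedge\vartheta$, with $\alpha$ a
differential on $E$ over $K$. We define $\lambda,H\in K$ and a divisor $J$ on
$C$ as follows.
\begin{itemize}
\item In the elliptic case, $\lambda=\Disc(E,\alpha)^{-1}$, the element $H$ is
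the Hasse invariant of $(E,\alpha)$, and $J$ is the divisor of poles of the
$j$--invariant. All three are computed on the Jacobian.
\item In the case of a cycle, the residues of $\alpha$ at the nodes are $\pm c$
for a single $c\ne0$, and $c^2\in K$ by Galois invariance. Put
$\lambda=c^{12}$, $H=c^{1-p}$ and $J=0$.
\end{itemize}
These do not depend on the dlt modification. Multiplying $\alpha$ by $a$
multiplies $\lambda$ by $a^{12}$ and $H$ by $a^{1-p}$. The Galois group acts
trivially on $K$, so $\Omega$ and $\zeta\Omega$ give the same $\lambda$. Hence
$r$ divides $12$, and $\sigma=\Omega^{-12}$ is a rational section of
$\OO_Y(12A)$ which generates it at $\eta$.

Define $\Q$--divisors on $C$ by
$$
\Theta=\tfrac1{12}(\dv\sigma)|_C,\qquad
\Lambda=\tfrac1{12}(\dv\lambda+J),\qquad
B=-(K_C+\Lambda+\Theta).
$$
Let $w\in C$ be a closed point, $t$ a uniformizer, and $\mu$ the coefficient of
$w$ in $\Lambda$. After a finite separable extension of $K$, each component of
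$E$ has a {\it standard model}\/ over every point above $w$: a semistable
elliptic curve, or $\PP^1$ with the two poles of $\alpha$ as disjoint sections.
By the definition of $\mu$, the differential $\alpha_0=t^{-\mu}\alpha$
generates the relative dualizing sheaf of this model, twisted by the two
sections in the second case. Indeed, on a semistable elliptic curve the
discriminant of a generator has order equal to the pole order of $j$. The Hasse
invariant of a generator is regular, so in both cases
\begin{equation}\label{hasse}
\ord_wH+(p-1)\mu\ge0 .
\end{equation}

\smallskip
{\it Step 5. The coefficients of $B$ are at most one.}
For $f\in K$ we have
$$
\Car(\alpha\wedge f\vartheta)=\alpha\wedge\Car(Hf\vartheta).
$$
This may be checked after a separable extension of $K$. It is immediate for
$\alpha=c\,dz/z$. For $\alpha=dz/y$ on a cubic $y^2=h(z)$, it holds because $H$
is the coefficient of $z^{p-1}$ in $h^{(p-1)/2}$, a polynomial of degree less
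than $2p-1$. The Cartier operator commutes with residues, so \eqref{phi} gives
$\phi_K(f)=\Car(\bar uHf\vartheta)/\vartheta$, where $\bar u$ is the image of
$u$ in $K$. In particular $H\ne0$.

The section $u\Omega^{1-p}$ has divisor $(p-1)\Gamma$, so
$\dv\bar u=(p-1)(\Gamma|_C-\Theta)$. The divisor of $\phi_K$ on $C$ is
therefore
$$
(p-1)(\Gamma|_C-\Theta-K_C)+\dv H=(p-1)(\Gamma|_C+B)+\dv H+(p-1)\Lambda .
$$
By \eqref{hasse} this is at least $(p-1)B$. Its coefficients are at most $p-1$
because $\phi_K(1)=1$, and the assertion follows.

\smallskip
{\it Step 6. Log discrepancies over $C$.}
Take $g:V\to Y$ and $S$ from Lemma \ref{extract}, so that
$L:=-(K_V+S)=g^*A$. All lc centers of $(V,S)$ lie in $S$ and dominate $W$. In
particular $V$ is klt. Let $T$ be the normalization of a component of $S$, and
write $g$ also for the map $T\to C$. The residue of $\sigma^{-1}$ is a rational
section $\tau$ of $\OO_T(12K_T)$ with $\dv\tau=-12(\Diff_T+g^*\Theta)$.

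Let $v$ be a prime divisor over $T$ lying above $w\in C$, and put $m=v(t)$. For
any $\Q$--divisor $G$ on $C$, the log discrepancy of $v$ is
\begin{equation}\label{discrepancy}
a(v;T,\Diff_T+g^*G)=1+\tfrac1{12}v(\tau)+m(\Theta_w-G_w)
=\varepsilon(v)+m(1-B_w-G_w),
\end{equation}
where subscripts denote coefficients at $w$, and
$$
\varepsilon(v)=1+\tfrac1{12}v(\tau)-m(\mu+\ord_w\vartheta+1)\in\tfrac1{12}\Z .
$$

We claim that $\varepsilon(v)\ge0$. Choose an lc place $\tilde T$ above $T$,
which we may take to be a component of $E$, and let $K_1=K(t^{1/12})$. The
factors of $k(\tilde T)\otimes_KK_1$ are Galois over $k(T)$ of degree prime to
$p$, and so are tamely ramified over $v$. The claim thus says that the
$2$--form $\alpha_0\wedge dt/t$ on these fields has at most simple poles above
$v$.

Let $K'$ be a finite separable extension of $K_1$ over which standard models
exist. Choose a $1$--form $\xi$ on $K'$ which has at most simple poles at the
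points above $w$, with residues there summing to $1$. A standard model,
together with its special fiber and marked sections, is an lc pair. Hence
$\alpha_0\wedge\xi$ has at most simple poles along every divisor above $w$. The
trace on forms of top degree preserves this property: for a finite separable
map of normal varieties $Z'\to Z$ and a prime divisor $P$ with reduced preimage
$P'$, the inclusion $\OO_Z(-P)\subseteq\OO_{Z'}(-P')$ dualizes to
$\omega_{Z'}(P')\to\omega_Z(P)$. Finally,
$\Tr(\alpha_0\wedge\xi)=\alpha_0\wedge\Tr_{K'/K_1}\xi$, and $\Tr_{K'/K_1}\xi$
has a simple pole with residue $1$ above $w$, so it is a unit multiple of
$dt/t$. This proves the claim.

Divisors which dominate $C$ are unaffected by $G$. So \eqref{discrepancy} shows
that
\begin{equation}\label{lc}
(T,\Diff_T+g^*G)\text{ is lc whenever $G\ge0$ and $B+G$ has coefficients at
most one.}
\end{equation}
Next apply \eqref{discrepancy}, with $G=0$, to a component $v$ of the fiber of
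$T$ over $w$. Its log discrepancy $a$ is $0$ or $1/d$ for some $d$, and
$1-B_w=(a-\varepsilon(v))/m$, which is nonnegative by Step 5. So either
$\varepsilon(v)=0$ or $d\le12$. Consequently the coefficients of $B$ lie in the
set $\Phi$ of Lemma \ref{rounding}, for
$$
I=\{1/d-j/12:\ 1\le d\le12,\ 0\le j\le12\}\cap[0,1].
$$
Let $n=n_2$ be the integer given by that lemma.

\smallskip
{\it Step 7. The complement.}
We claim that there are $B^+\ge B$, with coefficients at most one, and
$f\in K^*$ such that
$$
n(K_C+\Lambda+B^+)=\dv f .
$$
If $W$ is contracted to $x$, then $C$ is complete, $\deg\Theta>0$ and
$\deg\Lambda\ge0$. As $B\ge0$, this forces $C=\PP^1$, and we apply Lemma
\ref{rounding} with $a=2-\deg\Lambda$. Otherwise $C$ is finite over $X$. We
then put $B^+=\lceil nB\rceil/n$, choose $f$ with the required orders at the
finitely many points over $x$, and shrink $X$. In either case, set
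$G=B^+-B=\Theta+\frac1n\dv f\ge0$.

Let $\mathcal Q=\OO_V(nL)/\OO_V(nL-S)$. By Theorem \ref{known}(e), this is a
Cohen--Macaulay sheaf of dimension two. Lift $f$ to a unit
$\tilde f\in\OO_{Y,\eta}$. Then $\tilde f\sigma^{n/12}$ generates $\OO_V(nL)$
along $g^{-1}(\eta)$, and gives a section of $\mathcal Q$ there. A codimension
one point of $S$ which is not over $\eta$ is not an lc center, so $(V,S)$ is
plt near it. By Theorem \ref{known}(f), our section is regular at such a point
because $g^*G\ge0$. It is thus regular in codimension one, and extends to a
global section of $\mathcal Q$.

We have $\Delta_V=S+g^*\Gamma\ge0$, and $nL-\epsilon S$ is ample for small
$\epsilon>0$. By Lemma \ref{vanishing}(a), the section lifts to
$s\in H^0(V,\OO_V(nL))$. The divisor $\frac1n\dv s$ restricts to $g^*G$ on each
$T$. By \eqref{lc} and Lemma \ref{lift}, there is an $n_2$--complement at $x$.

\smallskip
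An $n$--complement is also a complement of any index divisible by $n$. We may
therefore take $N=\operatorname{lcm}(1,2,\dots,66,n_1,n_2)$.
\end{proof}

\begin{defn}\label{type}
Let $R$ be finitely generated over a field $k$ of characteristic zero. A {\it
model}\/ of $R$ consists of a finitely generated subring $A\subseteq k$ and a
flat $A$--algebra $R_A$ of finite type with $R_A\otimes_Ak\cong R$. The ring
$R$ is of {\it dense F--pure type}\/ if, for some model, the fibers
$R_A/\mathfrak nR_A$ are F--pure for a dense set of maximal ideals
$\mathfrak n$ of $A$. As in \cite{Si}, it is of {\it splinter type}\/ if a
dense set of these fibers are splinters, i.e., domains which are direct
summands of all their module--finite extension rings.
\end{defn}

\begin{proof}[Proof of Theorem \ref{main}]
Let $X=\Spec R$. Choose a log resolution $\pi:U\to X$, with $K_X=\pi_*K_U$,
such that the fractional ideal $\OO_X(-NK_X)$ generates an invertible sheaf
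$\OO_U(M)$. The divisor $\Xi=-K_U-\frac1NM$ is exceptional. A nonzero local
section $s$ of $\OO_X(-NK_X)$ defines a boundary $B=\frac1N\dv s-K_X$, whose
crepant pullback is
$$
\Xi+\tfrac1N(\dv s+M)\ge\Xi .
$$
The divisors $\dv s+M$ form a base point free system. By Bertini's theorem, a
general $s$ gives an lc pair $(X,B)$ provided that the coefficients of $\Xi$
are at most one.

Enlarge the ring $A$ in a model so that these data are defined over it. For
$\mathfrak n$ in a dense open set, the geometric fiber $X_{\mathfrak n}$ is
normal, $U_{\mathfrak n}$ is a resolution of it, and the components of $\Xi$
remain reduced and have no components in common. By generic freeness we may also
assume that $\OO_X(-NK_X)$ specializes to the reflexive sheaf
$\OO(-NK_{X_{\mathfrak n}})$, so that the displayed inequality holds on the
fiber. Choose such an $\mathfrak n$, of residue characteristic greater than
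five, with $X_{\mathfrak n}$ F--pure. If a component of $\Xi$ had coefficient
greater than one, then $X_{\mathfrak n}$ would have no $N$--complement at the
points of its image. This contradicts Theorem \ref{bounded}.
\end{proof}

\begin{cor}\label{splinter}
Let $R$ be a domain of dimension three, finitely generated over a field of
characteristic zero. If $R$ is of splinter type, then $R$ is log canonical.
\end{cor}

\begin{proof}
A splinter of finite type over a finite field is normal, and it is F--pure
because its Frobenius map is finite. Geometric normality of fibers is a
constructible condition, so $R$ is normal, and Theorem \ref{main} applies.
\end{proof}

\begin{disc}\label{cones}
Let $X$ be the affine cone over a normal projective surface $S$ with respect to
an ample Cartier divisor $P$, and suppose that $|-nK_S-jP|$ is empty for all
$j>0$. A section of $\OO_X(-nK_X)$ is then a sum of terms
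$s_j\in H^0(S,\OO_S(-nK_S+jP))$ with $j\ge0$. If its first nonzero term has
degree $j$, the exceptional divisor over the vertex has log discrepancy $-j/n$.
It follows, by adjunction, that $X$ has an $n$--complement at the vertex if and
only if $(S,\frac1n\dv s_0)$ is lc for some nonzero $s_0$.

Taking $n=N$ and $P$ sufficiently ample, we see that every F--split normal
projective surface of characteristic $p>5$ has an lc boundary $B$ with
$N(K_S+B)\sim0$. This is a uniform version of the theorem of Gongyo and Takagi.

Now let $S$ be the ruled surface which compactifies, by a section $C_0$, the
$\mathbb G_a$--torsor over an elliptic curve given by a nonzero class
$\xi\in H^1(\OO)$. Then $-K_S\sim2C_0$ is nef and not big, so the above applies
for all $n$ and $P$. A function on $S\setminus C_0$ with a pole of order $m>0$
forces $m\xi=0$. So in characteristic zero, and in characteristic $p>2n$, the
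only member of $|-nK_S|$ is $2nC_0$, and $X$ has no $n$--complement.

In characteristic $p$, however, the Frobenius image of $\xi$ is a multiple of
$\xi$, which gives a function with a pole of order $p$. Let $Z$ be its divisor
of zeros. The components of $Z$ are numerically proportional to $C_0$, so they
are disjoint, have arithmetic genus one, and dominate the elliptic curve. They
are therefore smooth, and $(S,C_0+Z/p)$ is lc. Thus the cone $X$ is log
canonical in every positive characteristic but not in characteristic zero, and
F--purity cannot be weakened to log canonicity in Theorem \ref{bounded}.
\end{disc}

\end{document}
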